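\documentclass[12pt]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath, amssymb, mathrsfs, amsfonts}

\newcommand{\ol}[1]{\overline{#1}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\p}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\DD}{\mathscr{D}}
\newcommand{\GG}{\mathscr{G}}
\newcommand{\TT}{\mathscr{T}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Km}{\operatorname{Km}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ord}{\operatorname{ord}}
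\newcommand{\mass}{\operatorname{mass}}
\newcommand{\Deg}{\operatorname{Deg}}
\newcommand{\dR}{\mathrm{dR}}

\begin{document}

\title[Bounded ranks of twists]{Bounded ranks of twists of abelian varieties with many moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d>0$ be an integer and let $A$ be an abelian variety over a finitely generated field $K$ of characteristic zero. We give a sufficient condition, in terms of the number of moduli of $A$, for the rank of $A$ to be bounded over all extensions of $K$ of degree at most $d$. The Galois groups and the ramification of these extensions are arbitrary. If $A$ is geometrically simple with surjective Kodaira--Spencer map, then more than $3d(d-1)$ moduli suffice.

With more than $24d^3$ moduli, the linear bound conjectured by Honda holds for all abelian extensions of all these fields. Hence, given enough moduli, the twists of $A$ by all Artin representations of a given dimension have bounded rank.
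\end{abstract}

\maketitle

\section{Introduction}

\subsection{Ranks of twists of abelian varieties}

Let $A$ be an abelian variety over a finitely generated field $K$. For each finite extension $L$ of $K$ the group $A(L)$ is finitely generated, and one would like to know how its rank depends on $L$.
\begin{enumerate}
\item Does $\rk A(L)$ stay bounded when $L$ runs through the extensions of $K$ of a given degree $d$?
\item Is there a constant $c$ such that $\rk A(L)\le c\,[L:K]$ for all $L$?
\end{enumerate}
For $d=2$, the first question asks whether the quadratic twists of $A$ have bounded rank. Over number fields, a positive answer to the second question was conjectured by Honda \cite{honda}.

Neither question has been decided for any non-zero abelian variety over a number field, and the conditional results point in both directions. Holmes and Pannekoek \cite{HP} proved that ranks of quadratic twists are unbounded if the Brauer--Manin obstruction controls weak approximation on the Kummer varieties $\Km(A^r)$ for all $r$; see \cite{KNS} for recent evidence for this hypothesis in the case of surfaces. On the other hand, Pasten \cite{pasten} deduced boundedness for twists of elliptic curves from a conjecture of Lang on Diophantine approximation, and the heuristics of \cite{PPVW} predict boundedness as well.

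\subsection{Function fields}

In positive characteristic both questions have a negative answer, by the examples of Tate and Shafarevich \cite{TS}. Over function fields of characteristic zero, the Ogg--Shafarevich bound for $\rk A(L)$ grows with the number of branch points of $L/K$, so it gives no answer. It is not known whether elliptic curves over $\C(t)$ have bounded rank; the rank can be as large as $76$ \cite{rank76}. For boundedness in abelian towers with a \emph{fixed} branch locus, see \cite{towers}.

Results that allow the branch locus to vary come from the study of curves on very general abelian varieties. Pirola \cite{pirola} showed that a very general abelian variety of dimension $g\ge 3$ contains no hyperelliptic curve. Voisin \cite{voisin} and Martin \cite{martin} showed that the gonality of the curves it contains tends to infinity with $g$. Such an abelian variety therefore acquires no non-constant points at all over extensions of $\C(t)$ of small degree. Our aim is to bound the rank also for abelian varieties that do gain points over infinitely many such extensions.

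\subsection{Abelian varieties with many moduli}\label{invariants}

Let $A$ be a simple abelian variety over an algebraically closed field $\ol K$ of characteristic zero. Let $k_A\subset\ol K$ be the smallest algebraically closed field over which $A$ can be defined; it is the algebraic closure of the field of moduli of $A$ with any polarization. The \emph{number of moduli} $m(A)$ is the transcendence degree of $k_A$ over $\Q$.

The derivations of $\ol K$ act on $\HH^1_{\dR}(A)$ through the Gauss--Manin connection. Let $k(A)$ be the least integer $k$ such that the derivatives of order at most $k$ of the elements of $\HH^0(A,\Omega^1)$ span $\HH^1_{\dR}(A)$, and put $k(A)=\infty$ if there is none. Thus $k(A)=1$ means that the Kodaira--Spencer map
$$
\HH^0(A,\Omega^1)\otimes \operatorname{Der}(\ol K)\rightarrow \HH^1(A,\OO)
$$
is surjective. We define the isogeny invariant
$$
\gamma(A)=\frac{m(A)}{2k(A)+1}.
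$$
For any non-zero abelian variety $A$ over a field $K$ of characteristic zero, we let $\gamma(A)$ be the minimum of $\gamma$ over the simple factors of $A_{\ol K}$. We will prove:

\begin{theorem}[see Corollary \ref{back_to_intro}]\label{intro_result}
Let $A$ be a non-zero abelian variety over a finitely generated field $K$ of characteristic zero, and let $d>0$ be an integer.
\begin{itemize}
\item[(i)] If $\gamma(A)>d(d-1)$, then $\rk A(L)$ is bounded as $L$ ranges over all extensions of $K$ of degree at most $d$.
\item[(ii)] If $\gamma(A)>8d^3$, then there is a constant $c$ such that $\rk A(L)\le c\,[L:K]$ whenever $L$ is a finite abelian extension of some extension of $K$ of degree at most $d$.
\item[(iii)] For each $n$ there is a number $\gamma_n$, depending only on $n$, with the following property. If $\gamma(A)>\gamma_n$, then the irreducible Artin representations of dimension at most $n$ occur in $A(\ol K)\otimes\C$ with bounded multiplicity.
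\end{itemize}
The same holds if $K$ is the function field of a curve over an algebraically closed field of characteristic zero, provided that points are taken modulo the constant part of $A$.
\end{theorem}

\begin{example}\label{hyperelliptic}
Let $g\ge 2$, let $K=\Q(a_1,\ldots,a_{2g-1})$, and let $A$ be the Jacobian of
$$
y^2=f(x)=x(x-1)(x-a_1)\cdots(x-a_{2g-1}).
$$
Then $A$ is geometrically simple \cite{mori}, and $m(A)=2g-1$ by Torelli's theorem. The cotangent space of the hyperelliptic locus consists of the quadratic differentials invariant under the hyperelliptic involution. The product of two non-zero regular $1$-forms is a non-zero element of this space, so $k(A)=1$. Hence $\gamma(A)=(2g-1)/3$. For instance, the rank of $A$ is bounded over all cubic extensions of $K$ if $g\ge 10$, and over all quintic extensions if $g\ge 31$.

The rank does go up over each of the fields $K(\sqrt{f(a)})$, where $a\ge2$ is an integer. Indeed, this field ramifies along the divisor $a_1=a$, where $A$ has good reduction, so the anti-invariant point $(a,\sqrt{f(a)})-\infty$ is not a torsion point.
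\end{example}

We do not obtain anything over number fields or for elliptic curves, where $m(A)\le 1$. Moreover, the number of moduli we need grows with $d$, so we do not prove Honda's inequality for all extensions at once.

The proof uses the differential operators that annihilate the periods of $A$. Applied to the abelian logarithms of points, they give algebraic functions; this idea is due to Manin \cite{manin}. In Section \ref{sec_criterion} we compare the zeros and poles of the generalized Wronskians of these functions along the branch locus, in the spirit of the zero estimates of Diophantine approximation \cite{roth}. The main point is to differentiate only along vector fields of small height that are tangent to as much of the branch locus as possible. The zeros then outnumber the poles, so that the Wronskians vanish. When the rank is large, this contradicts Manin's theorem of the kernel.

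\section{Artin representations and vector bundles}\label{sec_artin}

In this section, $F$ is an algebraically closed field containing $\C$, and $K$ is the function field of a smooth projective curve $\Gamma$ over $F$, of genus $g_\Gamma$. All places are trivial on $F$.

\subsection{Heights and lattices}

At each place of $\ol K$ we normalize the valuation $\ord$ so that $\ord(K^\ast)=\Z$. We give the set of places of $\ol K$ its usual measure: the places above a place $b'$ of a finite extension $K'$ have total measure $e/[K':K]$, where $e$ is the ramification index of $b'$ over $K$. The height of a point of $\p^n(\ol K)$ is
$$
h(\phi_0:\ldots:\phi_n)=-\int\min_i\ord(\phi_i),
$$
and we put $h(\phi)=h(1:\phi)$.

A \emph{lattice} in a finite-dimensional $K'$-vector space is a vector bundle with that generic fibre on the curve belonging to $K'$. Degrees of lattices are divided by $[K':K]$, so that they do not change when $K'$ is enlarged. As the characteristic is zero, the same is then true of the largest slope $\mu_{\max}$ of a subbundle and of the smallest slope $\mu_{\min}$ of a quotient bundle.

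\begin{lemma}\label{discriminant}
If $\phi\in\ol K$ has degree at most $d$ over $K$, then at most $2d(d-1)h(\phi)$ places of $K$ ramify in $K(\phi)$.
\end{lemma}
\begin{proof}
Let $d'$ be the degree of $\phi$. After scaling, the coefficients of its minimal polynomial are sections without common zero of a line bundle of degree $d'h(\phi)$. The discriminant is a form of degree $2d'-2$ in these sections. It is non-zero and vanishes at every ramified place.
\end{proof}

\subsection{The bundle attached to an Artin representation}

Let $V$ be an Artin representation of $K$, that is, a finite-dimensional complex representation of $G_K=\Gal(\ol K/K)$ with open kernel. Let $L$ be the field it cuts out, let $G=\Gal(L/K)$, and let $\pi\colon\Gamma_L\rightarrow\Gamma$ be the corresponding cover. We write $\Delta_V$ for the set of branch points of $\pi$, and we put
$$
B_V=\#\Delta_V,\qquad \LL_V=(\pi_\ast\OO_{\Gamma_L}\otimes_\C V)^G .
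$$
Let $b$ be a place of $K$ with uniformizer $x$. The completed stalk of $\LL_V$ at $b$ has a basis
\begin{equation}\label{local_basis}
x^{\alpha_j}e_j\qquad(0\le\alpha_j<1),
\end{equation}
where the $e_j\in V$ are eigenvectors of the inertia group. Hence $\pi^\ast\LL_V$ is a subsheaf of a trivial bundle, and $\deg\LL_V\ge -B_V\dim V$. It follows that
\begin{equation}\label{crude_slopes}
-B_V\dim V\le\mu_{\min}(\LL_V)\le\mu_{\max}(\LL_V)\le 0 .
\end{equation}
We need a better upper bound. Part (i) below is the familiar estimate for Tschirnhausen bundles; compare \cite{DP}. By a \emph{conjugate} of $V$ we mean its transform under an automorphism of the coefficient field $\C$. Conjugates have the same branch points.

\begin{proposition}\label{slopes}
Let $V$ be a non-trivial irreducible constituent of $\Ind_{L_0}^K\chi$, where $[L_0:K]\le d$ and $\chi$ is a character of finite order of $G_{L_0}$.
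\begin{itemize}
\item[(i)] If $\chi=1$, then $\mu_{\max}(\LL_V)\le g_\Gamma-B_V/(d(d-1))$.
\item[(ii)] In general, $\mu_{\max}(\LL_{V'})\le g_\Gamma-(B_V-1)/(8d^3)$ for some conjugate $V'$ of $V$.
\end{itemize}
\end{proposition}
\begin{proof}
Fix a point $b_0\in\Gamma$, and let $\sigma(V)\ge0$ be the least integer $\sigma$ for which $\LL_V(\sigma b_0)$ has a non-zero section $u$. By Riemann--Roch, $\mu_{\max}(\LL_V)\le g_\Gamma-\sigma(V)$.

Choose a non-zero $\lambda\in V^\vee$ on which $G_{L_0}$ acts through $\chi^{-1}$, and put $\phi=\lambda(u)\in\ol K$. The conjugates of $\phi$ are the elements $(g\lambda)(u)$ with $g\in G_K$, and their poles are bounded by $\sigma(V)b_0$. The $g\lambda$ span $V^\vee$, so $\phi\ne0$. For the same reason, the normal subgroup of $G_K$ fixing all conjugates of $\phi$ fixes the coordinates of $u$. Since $u$ is invariant, this subgroup fixes a non-zero vector of $V$, and so it acts trivially on $V$. Therefore every point of $\Delta_V$ ramifies in $K(\phi)$.

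If $\chi=1$, then $\phi\in L_0$ has degree $d'\le d$. The discriminant of its minimal polynomial is a non-zero section of $\OO(d'(d'-1)\sigma(V)b_0)$ that vanishes on $\Delta_V$. This proves (i).

For (ii), let $q$ be the order of $\chi$, and let $\sigma$ be the maximum of $\sigma(V')$ over the conjugates of $V$. For each $a\in(\Z/q\Z)^\ast$, the construction above gives $\phi_a\in\ol K^\ast$ with poles bounded by $\sigma b_0$, on which $G_{L_0}$ acts through $\chi^{-a}$; we take $\phi_1=\phi$. By the Chinese remainder theorem, each $a\in\Z/q\Z$ is a sum of at most three units. Let $\psi_a$ be the corresponding product of at most three of these functions. Then
$$
\phi^{\,q}=\prod_{a\in\Z/q\Z}\frac{\phi\,\psi_a}{\psi_{a+1}},
$$
and every factor lies in $L_0$ and has height at most $4\sigma$. Let $L_1\subset L_0$ be the extension of $K$ generated by the factors. It is generated by at most $d-1$ of them, so it has at most $8d(d-1)^2\sigma$ branch points by Lemma \ref{discriminant}.

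The Kummer extension $L_1(\phi)/L_1$ ramifies only at zeros and poles of $\phi$. These lie above $b_0$, or above one of the at most $2d\sigma$ zeros of $\phi_1\phi_{-1}\in L_0$. Hence
$$
B_V\le\bigl(8d(d-1)^2+2d\bigr)\sigma+1\le 8d^3\sigma+1,
$$
which proves (ii).
\end{proof}

\subsection{Ranks of twists}\label{ranks}

Let $A$ be an abelian variety over $K$. Its \emph{constant part} $A_0\subset A(\ol K)$ is the image of the group of $F$-points of the $\ol K/F$-trace of $A$. We define the rank of the twist of $A$ by $V$ to be
$$
r(A,V)=\dim_\C\bigl((A(\ol K)/A_0)\otimes V\bigr)^{G_K}.
$$
It is finite by the Lang--N\'eron theorem, and it does not change when $F$ is replaced by a larger algebraically closed field; see \cite{conrad}. It is additive in $V$ and takes the same value on conjugate representations.

\begin{lemma}\label{ogg}
There is a constant $c$, independent of $V$, such that $r(A,V)\le c\,(B_V+1)\dim V$.
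\end{lemma}
\begin{proof}
Let $\Gamma^\circ\subset\Gamma$ be the complement of $\Delta_V$ and of the places of bad reduction of $A$. Identify $\C$ with $\ol\Q_\ell$. Kummer theory embeds the space defining $r(A,V)$ in $\HH^1(\Gamma^\circ,T_\ell A\otimes V)$. The fundamental group of $\Gamma^\circ$ is topologically generated by $O(B_V+1)$ elements, and the lemma follows.
\end{proof}

\section{Derivatives of abelian logarithms}\label{sec_logs}

We now fix the setting for this section and the next. The field $F$ is the algebraic closure of $\C(t_2,\ldots,t_p)$, and $K=F(\Gamma)$ is a finite extension of $F(t_1)$. All derivations are $\C$-linear, and we write $\partial_j=\partial/\partial t_j$. We fix a geometrically simple abelian variety $A$ over $K$ such that:
\begin{itemize}
\item[(a)] $A$ is semistable at every place of $K$, and either $A_0=0$ or $A$ is the base change of an abelian variety over $F$;
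\item[(b)] $k=k(A)$ is finite, and a transcendence basis $\tau_1,\ldots,\tau_m$ of $k_A$ over $\Q$ remains algebraically independent over $\C$.
\end{itemize}
By (b), every derivation $k_A\rightarrow\ol K$ extends to a $\C$-linear derivation of $\ol K$. So $k(A)$ can be computed with $\C$-linear derivations.

We let $V$ be a non-trivial irreducible Artin representation of bounded dimension, and we drop the subscripts from $\LL_V$, $\Delta_V$ and $B_V$. Constants may depend on $A$, on $K$ and on the bound for $\dim V$, but not otherwise on $V$. By (a), the space
$$
W=(A(L)\otimes V)^G
$$
has dimension $r(A,V)$.

\subsection{An extension of connections}

Let $\Theta$ be the bundle on $\Gamma$ whose stalk at $b$ consists of the derivations of $K$ that preserve $\OO_b$. We call $\delta\in\Theta_b$ \emph{tangent} at $b$ if it also preserves the maximal ideal. Tangent derivations preserve $\LL_b$, and they remain tangent in finite extensions of $K$.

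Let $\omega$ be the bundle of invariant differentials of the N\'eron model of $A$. The Gauss--Manin connection has regular singularities \cite[II.7.9]{deligne_ed}. We may therefore fix a lattice $H\supset\omega$ in $\HH^1_{\dR}(A/K)$ that is stable under tangent derivations at every place. We also fix a finite set of places $\Sigma$ such that, for $b\notin\Sigma$:
\begin{itemize}
\item $x=t_1-t_1(b)$ is a uniformizer, and the $\partial_j$ form a basis of $\Theta_b$;
\item $H_b$ is stable under $\Theta_b$, and is spanned by the derivatives of order at most $k$ of the elements of $\omega_b$.
\end{itemize}
We put $S=\omega\otimes\LL^\vee$ and $N=H\otimes\LL^\vee$. Their generic fibres are $S_K\subset N_K$.

Choose a $G$-stable free subgroup $\PP\subset A(L)$ of finite rank with $W\subset\PP\otimes V$. The dual of the de Rham realization of the $1$-motive $[\PP\rightarrow A]$ is an extension of connections
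$$
0\rightarrow\Hom(\PP,L)\rightarrow \mathscr M\rightarrow\HH^1_{\dR}(A/L)\rightarrow0,
$$
to which the invariant differentials lift canonically \cite[\S10]{hodge3}. We tensor it with $V^\vee$, push it out along $(\PP\otimes V)^\vee\rightarrow W^\vee$, and take $G$-invariants. This gives an extension of connections
\begin{equation}\label{extension}
0\rightarrow W^\vee\otimes K\rightarrow M\rightarrow N_K\rightarrow0,
\end{equation}
with the trivial connection on the left, and a $K$-linear lift $s\colon S_K\rightarrow M$.

Analytically, horizontal linear forms on $\mathscr M$ are given by integration along paths from $0$ to points of $\PP$. So let $w=\sum P_j\otimes e_j\in W$, with $P_j\in\PP$. Choose local analytic logarithms $z_j$ of the $P_j$ in the Lie algebra of $A$, and put $z=\sum z_j\otimes e_j$. Then there is a local horizontal linear form on $M$ that equals $w$ on $W^\vee$ and sends $s(\sigma)$ to $\langle\sigma,z\rangle$. Consequently, if the $Q_a$ are differential operators and $u=\sum Q_a\,s(\sigma_a)$ lies in $W^\vee\otimes \ol K$, then
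\begin{equation}\label{manin_map}
\langle u,w\rangle=\sum_a Q_a\langle\sigma_a,z\rangle .
\end{equation}
These are Manin's maps.

\begin{lemma}\label{integrality}
Let $b'$ be a place of a finite extension $K'$ of $K$, lying above $b$. Let $\sigma_a\in S_b$, and let the $Q_a$ belong to the ring generated by $\OO_{b'}$ and the derivations preserving $\OO_{b'}$. If $u=\sum Q_a\,s(\sigma_a)$ lies in $W^\vee\otimes K'$, then it lies in $W^\vee\otimes\OO_{b'}$.
\end{lemma}
\begin{proof}
Spread out all curves to smooth complex varieties, so that places become divisors, and work near general points of these divisors. Let $w=\sum P_j\otimes e_j\in W$. Since $A$ is semistable, we may replace the $P_j$ by multiples, and rescale the $e_j$, so that the $P_j$ extend to sections of the pull-back of the identity component of the N\'eron model. They then have logarithms $z_j$ that are holomorphic across the chosen divisor of $L$ above $b$.

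As $w$ is $G$-invariant, \eqref{manin_map} also holds for each translate of $z$ under the inertia group, and hence for the average of these translates. The average is a holomorphic section of $\omega^\vee\otimes\LL$. So the right-hand side of \eqref{manin_map} is holomorphic along $b'$.
\end{proof}

\subsection{Operators of order $k+1$}

Let $\DD_j$ be the sheaf of differential operators spanned over $\OO_\Gamma$ by the products of at most $j$ sections of $\Theta$. We put $U=\DD_{k+1}\otimes S$, with $\OO_\Gamma$ acting on the left. This bundle is filtered with quotients $\operatorname{Sym}^j\Theta\otimes\omega\otimes\LL^\vee$, for $0\le j\le k+1$. The bundles $\operatorname{Sym}^j\Theta\otimes\omega$ do not depend on $V$. Filtering them by line bundles and using \eqref{crude_slopes}, we get
\begin{equation}\label{slopes_U}
\mu_{\min}(U)\ge-\mu_{\max}(\LL)-O(1),\qquad \mu_{\max}(U)\le O(B+1).
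\end{equation}
The rule $Q\otimes\sigma\mapsto Q\,s(\sigma)$ maps the generic fibre of $U$ onto a subspace $M_0$ of $M$, and $M_0$ surjects onto $N_K$. Let $E_0$ be the subbundle of the trivial bundle $W^\vee\otimes\OO_\Gamma$ with generic fibre $M_0\cap(W^\vee\otimes K)$.

In local computations we pass to completions without changing the notation. Using the basis dual to \eqref{local_basis}, write $N_b=N_b'\oplus N_b''$, where $N_b'$ collects the terms with $\alpha_j=0$ and $N_b''$ the others. For $j\in\Z$ we put
$$
N(j)=N'_b\oplus x^{-j}N''_b .
$$

\begin{lemma}\label{local}
Let $N_0$ be the image of $U_b$ in $N_K$.
\begin{itemize}
\item[(i)] There is a constant $c$ such that $x^cN_b\subset N_0\subset x^{-k-1}N_b$ at every place $b$.
\item[(ii)] Let $b\notin\Sigma$ and $\delta\in\Theta_b$. If $\delta$ is tangent, then it preserves $N(j)$. Otherwise $N(j)+\delta N(j)=N(j+1)$.
\item[(iii)] If $b\notin\Sigma$, then $N(1-k)\subset N_0\subset N(1+k)$.
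\end{itemize}
\end{lemma}
\begin{proof}
We may treat each exponent $\alpha$ separately, so that $S_b=x^{-\alpha}\omega_b$ and $N_b=x^{-\alpha}H_b$. If $Q\in\DD_k$, then $x^{k-\alpha}Qx^{\alpha}\in\DD_k$. Hence
\begin{equation}\label{conjugation}
\DD_k(x^{-\alpha}\omega_b)\supset x^{k-\alpha}\DD_k\,\omega_b .
\end{equation}
The lattice $\DD_k\,\omega_b$ has full rank, does not depend on $V$, and equals $H_b$ outside $\Sigma$. This gives the first inclusion in (i). The second one holds because the elements of $x\Theta_b$ are tangent.

Parts (ii) and (iii) are clear when $\alpha=0$. Let $0<\alpha<1$. For $\eta\in H_b$ we have
$$
\delta(x^{-j-\alpha}\eta)\equiv-(j+\alpha)\,\delta(x)\,x^{-j-1-\alpha}\eta \pmod{x^{-j-\alpha}H_b},
$$
and $j+\alpha\ne0$. This proves (ii). By \eqref{conjugation}, the image of $\DD_k\otimes S_b$ contains $N(-k)$. Part (iii) now follows from (ii).
\end{proof}

\begin{lemma}\label{degree_E0}
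We have $\deg E_0\ge-O(B+1)$.
\end{lemma}
\begin{proof}
By Lemma \ref{local}, the bundle $U$ maps to the twist of $N$ by the divisor $(k+1)(\Delta+\Sigma)$. Let $I$ be the kernel. The source and the target have bounded rank, and all their slopes are $O(B+1)$ in absolute value, by \eqref{crude_slopes} and \eqref{slopes_U}. Hence $\deg I\ge-O(B+1)$, while every subsheaf of $I$ has degree at most $O(B+1)$. So every quotient of $I$ has degree at least $-O(B+1)$. By Lemma \ref{integrality}, the bundle $I$ maps to $E_0$, and this map is generically surjective.
\end{proof}

\subsection{The theorem of the kernel}

We will use Manin's theorem in the following form.

\begin{proposition}\label{kernel}
Let $v$ be a derivation of $\ol K$ that does not vanish on $k_A$. Then no proper subspace of $W^\vee\otimes\ol K$ containing $E_0$ is stable under $v$.
\end{proposition}
\begin{proof}
Suppose that there is such a subspace. The entries of its reduced echelon basis are killed by $v$. So it is annihilated by a non-zero $w\in W\otimes\ol K$ whose coordinates $w_1,\ldots,w_r$ are killed by $v$. Since $M_0$ surjects onto $N_K$, there is a unique linear form $f$ on $M\otimes\ol K$ that vanishes on $M_0$ and equals $w$ on $W^\vee$.

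Let $\delta$ be any derivation that kills the $w_i$. Then $\delta f$ vanishes on $W^\vee$. It also vanishes on $\DD_k\,s(S_K)$, because $\delta$ maps this space into $M_0\otimes\ol K$. These two spaces span $M$, so $\delta f=0$.

Choose a smooth complex variety $X$, with function field contained in $\ol K$, over which $A$ extends to a polarized abelian scheme and the elements of $\PP$ extend to sections. We may assume that $f$ and $w$ are defined over $X$, that $w$ vanishes nowhere, and that $w\colon X\rightarrow W$ is smooth onto its image. The kernel of $v$ is an algebraically closed field that contains the $w_i$ and does not contain $k_A$. So the moduli map of $A$ is non-constant on the general fibres of $w$. Let $o\in X$ be a very general point. Then the fibre of $A$ at $o$ is simple, the group $\PP$ injects into it, and there is a smooth connected curve $Y\subset X$ through $o$ on which $w$ is constant and the moduli map is not. It follows that $A|_Y$ has trivial $\C(Y)/\C$-trace. By the Lang--N\'eron theorem, its group of sections is finitely generated.

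Let $\mathbb H$ be the local system of first homology groups of $A|_Y$. The monodromy of logarithms gives a homomorphism $\PP\rightarrow\HH^1(Y,\mathbb H)$. It is injective. Indeed, if $P$ has a single-valued logarithm $z$, then the sections $\exp(z/n)$ are components of the finite \'etale covers $[n]^{-1}P$ of $Y$, so they are algebraic. Thus $P$ is infinitely divisible in a finitely generated group, and $P=0$.

On the other hand, $f|_Y$ is a single-valued horizontal linear form lifting $w(o)$. So the non-zero element $w(o)\in\PP\otimes V$ maps to zero in $\HH^1(Y,\mathbb H)\otimes V$. This is a contradiction.
\end{proof}

\section{A criterion for the boundedness of ranks}\label{sec_criterion}

We keep the setting of Section \ref{sec_logs}.

\begin{theorem}\label{criterion}
Let $\mathscr C$ be a set of non-trivial irreducible Artin representations of $K$ of bounded dimension. Assume that there are constants $\kappa>0$ and $c_0$ such that
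\begin{itemize}
\item[(i)] $\mu_{\max}(\LL_V)\le c_0-\kappa B_V$ for all $V\in\mathscr C$;
\item[(ii)] $\kappa\,\gamma(A)>1$.
\end{itemize}
Then $r(A,V)$ is bounded for $V\in\mathscr C$.
\end{theorem}

The proof takes up the whole section. Suppose that there is a sequence $V_\nu\in\mathscr C$ with $r(A,V_\nu)\rightarrow\infty$. By Lemma \ref{ogg}, the number of branch points tends to infinity too. We put $e=2k+1$, and we use (ii) to choose a real number $\theta$ with
\begin{equation}\label{theta}
1/m<\theta<\kappa/e .
\end{equation}

Fix a non-principal ultrafilter on the set of indices $\nu$. From now on, all objects depend on $\nu$, which we omit from the notation. Limits and the symbol $o(B)$ refer to the ultrafilter. Statements are meant to hold for all $\nu$ in some member of the ultrafilter, and sequences that agree on a member are identified. The integers $n$ below do not depend on $\nu$. For a sequence of lattices $\Lambda$ we put
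$$
\Deg\Lambda=\lim\frac{\deg\Lambda}{B}\in[-\infty,\infty].
$$

\subsection{Small derivations}

A sequence $\phi$ of elements of $\ol K$ is \emph{small} if its degree over $K$ is bounded and $h(\phi)=o(B)$. The small sequences form a field. This field is stable under the $\partial_j$. For sequences in $K$, this follows by counting poles, and in general it follows by differentiating the minimal polynomial. A \emph{small derivation} is a combination of the $\partial_j$ with small coefficients. A \emph{small extension} is a sequence of fields $K'$ generated over $K$ by finitely many small sequences. By Lemma \ref{discriminant}, it has $o(B)$ branch points.

Let $K'$ be a small extension, given together with finitely many small elements of $K'$. We call a place of $K$ \emph{bad} if it belongs to $\Sigma$, ramifies in $K'$, or lies below a pole of one of the given elements. There are $o(B)$ bad places. Places above bad places are also called bad, and all other places are called \emph{good}.

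Let $Z$ be a sequence of measurable sets of places of $\ol K$ above $\Delta$. We let $\mass(Z)\in[0,1]$ be the limit of the measure of $Z$ divided by $B$. Let $\TT(Z)$ be the set of small derivations that are tangent at all places of $Z$ outside a subset of mass zero. As bad places have mass zero, $\TT(Z)$ is a vector space over the field of small sequences, and it is closed under brackets.

Consider the sets $Z$ for which the codimension of $\TT(Z)$ in the space of all small derivations satisfies
\begin{equation}\label{greedy}
\operatorname{codim}\TT(Z)\le\mass(Z)/\theta .
\end{equation}
The empty set is one of them. We choose one for which $\TT=\TT(Z)$ has the least possible dimension.

By \eqref{theta}, we have $\operatorname{codim}\TT<m$. The small derivations that kill $\tau_1,\ldots,\tau_m$ form a subspace of codimension $m$, so they do not contain $\TT$. Let $v_1,\ldots,v_l$ be the reduced echelon basis of $\TT$ with respect to the $\partial_j$. Then
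\begin{equation}\label{not_vertical}
\text{some $v_j$ does not vanish on $k_A$.}
\end{equation}
The brackets $[v_i,v_j]$ lie in $\TT$ and their pivot coordinates are zero. So the $v_j$ commute.

\subsection{Two lattices}

Let $K'$ be a small extension containing the coefficients of the $v_j$, and include these coefficients among the elements that define the bad places. Let $M_n\subset M\otimes K'$ be the $K'$-span of the spaces $v^\beta M_0$, where $\beta$ is a multi-index with $|\beta|\le n$. Put $M_{-1}=0$ and
$$
\GG_n=M_n/M_{n-1}.
$$
The $v_j$ induce commuting $K'$-linear maps $\xi_j\colon\GG_n\rightarrow\GG_{n+1}$. For fixed $n$, the dimension of $M_n$ is bounded, so $\rho_n=\dim\GG_n$ is a well-defined integer.

We define two lattices in $\GG_n$. The first is
$$
\Lambda_n'=\sum_{|\beta|=n}\xi^\beta\,(\text{image of $U$ in $\GG_0$}).
$$
It satisfies $\xi_j\Lambda'_n\subset\Lambda'_{n+1}$. For the second, let $E_n$ be the subbundle of the trivial bundle $W^\vee\otimes\OO$ with generic fibre $M_n\cap(W^\vee\otimes K')$. Since $M_0$ surjects onto $N_K$, the quotient
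$$
\Lambda_n=E_n/E_{n-1}
$$
is a lattice in $\GG_n$ for $n\ge1$. Both lattices are compatible with extensions of $K'$.

\begin{lemma}\label{comparison}
Fix $n\ge1$, and let $b'$ be a place of $K'$ above $b$. The following statements hold for the stalks at $b'$.
\begin{itemize}
\item[(i)] If $b'$ is bad, then $y_{b'}\Lambda_n'\subset\Lambda_n$ for an integral element $y_{b'}\neq 0$. These elements can be chosen so that the integral of $\ord(y_{b'})$ over the bad places is $o(B)$.
\item[(ii)] If $b'$ is good and $b\notin\Delta$, then $\Lambda_n'\subset\Lambda_n$.
\item[(iii)] If $b'$ is good, then $\Lambda'_n/(\Lambda_n\cap\Lambda_n')$ is killed by $x^e$ and has length at most $e\dim N_K$.
\item[(iv)] If $b'$ is good, all $v_j$ are tangent at $b'$, and $n>2k\dim N_K$, then $\Lambda_n'\subset\Lambda_n$.
\item[(v)] Suppose that $b'$ is good, that some $v_j$ is not tangent at $b'$, and that $n\ge e$. If $c_j\in\OO_{b'}$ are such that $\sum c_jv_j$ is tangent, then $(\sum c_j\xi_j)^e\Lambda'_{n-e}\subset\Lambda_n$.
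\end{itemize}
\end{lemma}
\begin{proof}
Call an element of $M\otimes K'$ \emph{regular} if it has the form $\sum Q_a\,s(\sigma_a)$ described in Lemma \ref{integrality}. Suppose that regular elements $u\in M_n$ and $u'\in M_{n-1}$ have the same image in $N_K\otimes K'$. Then $u-u'$ lies in the stalk of $E_n$, by that lemma. So the class of $u$ in $\GG_n$ lies in $\Lambda_n$. We use this observation in each case.

Let $b'$ be bad. There is a constant $c_1\ge 0$ such that, at every place of $K$, the derivations $x^{c_1}\partial_j$ are tangent. Let $y$ be the product of $x^{c_1}$ with a least common denominator at $b'$ of the coefficients of the $v_j$. Then the $yv_j$ preserve $\OO_{b'}$ and $N_b\otimes\OO_{b'}$. Let $u_0$ be in the image of $U_b$, and let $c$ be as in Lemma \ref{local}(i). The element
$$
x^{c+k+1}(yv_{j_1})\cdots(yv_{j_n})\,u_0
$$
is regular, and its image in $N_K\otimes K'$ lies in $N_0\otimes\OO_{b'}$. So we may take $y_{b'}=x^{c+k+1}y^n$. There are $o(B)$ bad places and the coefficients of the $v_j$ are small, which gives the estimate in (i).

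Now let $b'$ be good, so that $K$ and $K'$ have the same completion at $b'$. The $\OO_{b'}$-span of the elements $v^\beta u_0$ with $|\beta|\le n$ consists of regular elements. Its image in $\GG_n$ is $\Lambda_n'$. Let $N_n$ be its image in $N_K\otimes K'$, so that $N_{n+1}=N_n+\sum_j v_jN_n$. By the observation above, $\Lambda'_n/(\Lambda_n\cap\Lambda'_n)$ is a quotient of $N_n/N_{n-1}$.

If $b\notin\Delta$, then $N_n=N_b$ for all $n$. This proves (ii). If all $v_j$ are tangent, then Lemma \ref{local} gives
$$
N(1-k)\subset N_0\subset N_1\subset\cdots\subset N(1+k).
$$
This chain is constant as soon as two consecutive terms agree. This proves (iv), and also (iii) in this case. If some $v_j$ is not tangent, then Lemma \ref{local} and induction give
$$
N(n+1-k)\subset N_n\subset N(n+1+k)\qquad(n\ge0).
$$
In particular $N_{n-1}\supset N(n-k)$, which proves (iii). Finally, if $\eta=\sum c_jv_j$ is tangent, then
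$$
\eta^eN_{n-e}\subset N(n-e+1+k)=N(n-k)\subset N_{n-1}.
$$
Together with the observation above, this proves (v).
\end{proof}

\begin{lemma}\label{degrees}
The numbers $\Deg\Lambda_n$ and $\Deg\Lambda'_n$ are finite for $n\ge1$. There is a constant $C$ such that, for all $n\ge1$,
$$
\Deg\Lambda_n'\ge\kappa\rho_n,\qquad
\sum_{j=1}^n\Deg\Lambda_j\le C,\qquad
\sum_{j=1}^n\Deg\Lambda'_j\le C(n+1).
$$
\end{lemma}
\begin{proof}
The lattice $\Lambda'_n$ is a quotient of a sum of copies of $U$. So the first inequality follows from \eqref{slopes_U} and assumption (i) of Theorem \ref{criterion}. Next, we have $\sum_{j=1}^n\deg\Lambda_j=\deg E_n-\deg E_0$. Here $\deg E_n\le0$, because $E_n$ is a subbundle of a trivial bundle. The second inequality thus follows from Lemma \ref{degree_E0}. By Lemma \ref{comparison}(i)--(iii), we have
$$
\Deg\Lambda_j\ge\Deg\Lambda_j'-e\dim N_K .
$$
This gives the third inequality and the finiteness.
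\end{proof}

\subsection{The vanishing of $\GG_n$}

\begin{proposition}\label{vanishing}
We have $\rho_n=0$ for all sufficiently large $n$.
\end{proposition}
\begin{proof}
Let $\mathbb K$ be the ultraproduct of the fields $K'$. The ultraproducts of the spaces $\GG_n$ form a graded module $\GG$ over $R=\mathbb K[\xi_1,\ldots,\xi_l]$. It is generated by its finite-dimensional part of degree zero, and its Hilbert function is $\rho_n$. By Lemma \ref{degrees}, we have $\rho_1+\cdots+\rho_n=O(n)$. So $\rho_n$ is eventually equal to a constant $\rho$. We suppose that $\rho>0$.

The support of $\GG$ in $\p^{l-1}$ is finite. Let $K''$ be obtained from $K'$ by adjoining the ratios of the coordinates of its points; the degree of $K''$ over $K$ is bounded. After this extension, $\GG$ has a finite filtration by graded submodules, each quotient of which is a shift of $R/\mathfrak p$, where $\mathfrak p$ is the irrelevant ideal or the ideal of a rational point. Exactly $\rho$ quotients are of the second kind. Let
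$$
\ell_i=(\ell_{i1}:\ldots:\ell_{il})\qquad(1\le i\le\rho)
$$
be the corresponding points, which need not be distinct. We scale each of them so that one coordinate is $1$. In every large degree $n$, we can identify the $i$-th quotient with $K''$ in such a way that $\xi_j$ acts as multiplication by $\ell_{ij}$. Each step below involves finitely many degrees, so that this filtration is available for the individual indices $\nu$.

The lattices $\Lambda_n$ and $\Lambda_n'$ induce lattices $\lambda_{i,n}$ and $\lambda'_{i,n}$ of rank one in these copies of $K''$, and
$$
\deg\Lambda_n=\sum_i\deg\lambda_{i,n},\qquad \deg\Lambda'_n=\sum_i\deg\lambda'_{i,n}.
$$

\emph{Step 1: the points $\ell_i$ are small.} For all $j$ we have $\ell_{ij}\lambda'_{i,n}\subset\lambda'_{i,n+1}$. In particular
\begin{equation}\label{monotone}
\lambda'_{i,n}\subset\lambda'_{i,n+1},
\end{equation}
and $\deg\lambda'_{i,n+1}\ge\deg\lambda'_{i,n}+h(\ell_i)$. Hence, for large $n$,
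$$
\Deg\Lambda'_{n+1}\ge\Deg\Lambda'_n+\sum_i\lim\frac{h(\ell_i)}{B}.
$$
If the last sum were positive, then $\Deg\Lambda'_n$ would tend to infinity with $n$, contrary to Lemma \ref{degrees}. So the $\ell_{ij}$ are small. We now replace $K'$ by the small extension $K''$, and we include the $\ell_{ij}$ among the elements that define the bad places.

\emph{Step 2: each $\ell_i$ is conormal to only a small part of $\Delta$.} Let $Z_i$ be the set of good places above $\Delta$ at which the reduction of the vector $(v_1x,\ldots,v_lx)$ is non-zero and proportional to the reduction of $\ell_i$. We claim that
\begin{equation}\label{small_mass}
\mass(Z_i)<\theta .
\end{equation}
Suppose not. At every place of $Z_i$, some $v_j$ is not tangent. So $Z\cap Z_i$ has mass zero, and $\TT(Z\cup Z_i)$ is a proper subspace of $\TT$. This subspace contains all $\sum c_jv_j$ with small $c_j$ such that $\sum c_j\ell_{ij}=0$, so it is a hyperplane in $\TT$. In passing from $Z$ to $Z\cup Z_i$, the codimension thus goes up by one, while the mass goes up by at least $\theta$. So $Z\cup Z_i$ satisfies \eqref{greedy}, contrary to the choice of $Z$.

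\emph{Step 3: comparison of degrees.} Let $n$ be large. We compare $\lambda_{i,n}$ with $\lambda'_{i,n-e}$ at each place, using Lemma \ref{comparison} and \eqref{monotone}.
\begin{itemize}
\item At a bad place, $\lambda_{i,n}\supset y_{b'}\lambda'_{i,n-e}$, by (i).
\item At a place of $Z_i$, we have $\lambda_{i,n}\supset x^e\lambda'_{i,n-e}$, by (iii).
\item At a good place that is not above $\Delta$, or at which all $v_j$ are tangent, $\lambda_{i,n}\supset\lambda'_{i,n-e}$, by (ii) and (iv).
\item At any other place, the reductions of $(v_1x,\ldots,v_lx)$ and $\ell_i$ are linearly independent. So we can choose $c_j\in\OO_{b'}$ such that $\sum c_jv_j$ is tangent and $\sum c_j\ell_{ij}$ is a unit. The map $(\sum c_j\xi_j)^e$ respects the filtration of $\GG$, and acts on the $i$-th quotient as a unit. By (v), we again get $\lambda_{i,n}\supset\lambda'_{i,n-e}$.
\end{itemize}
We take degrees and sum over $i$. By \eqref{small_mass} and Lemma \ref{degrees}, this gives
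$$
\Deg\Lambda_n\ge\Deg\Lambda'_{n-e}-e\sum_{i=1}^\rho\mass(Z_i)\ge\rho\,(\kappa-e\theta)
$$
for all large $n$. The right-hand side is positive by \eqref{theta}. So the sums $\sum_{j=1}^n\Deg\Lambda_j$ are unbounded, which contradicts Lemma \ref{degrees}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
By Proposition \ref{vanishing}, there is a fixed $n$ with $M_{n+1}=M_n$. Then $M_n$ is stable under the $v_j$, and so is the generic fibre of $E_n$. This fibre contains $E_0$. Its dimension is bounded, whereas $\dim W$ tends to infinity, so it is a proper subspace of $W^\vee\otimes K'$. In view of \eqref{not_vertical}, this contradicts Proposition \ref{kernel}.
\end{proof}

\section{Honda's conjecture and ranks of twists}

In this section, $K$ is a field of characteristic zero that is either finitely generated, or the function field of a curve over an algebraically closed field $F$. We define $r(A,V)$ as in Section \ref{ranks}, with $A_0=0$ in the finitely generated case. In both cases we write
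$$
\rk A(L)=r(A,\Ind_L^K1).
$$
This is the rank of $A(L)$, taken modulo the constant part in the second case.

\begin{theorem}\label{main}
Let $A$ be a non-zero abelian variety over $K$, and let $d>0$ be an integer. Let $L_0$ range over the extensions of $K$ of degree at most $d$, and $\chi$ over the characters of finite order of $G_{L_0}$.
\begin{itemize}
\item[(i)] If $\gamma(A)>d(d-1)$, then $r(A,\Ind_{L_0}^K1)$ is bounded.
\item[(ii)] If $\gamma(A)>8d^3$, then $r(A,\Ind_{L_0}^K\chi)$ is bounded.
\end{itemize}
\end{theorem}
\begin{proof}
By Mackey's formula, the restriction of a representation as in (i) or (ii) to a closed subgroup of $G_K$ is a sum of at most $d$ representations of the same kind. So we may replace $K$ by a finite extension. We may therefore assume that $A$ is geometrically simple. As $\gamma(A)>0$, we have $m(A)\ge1$ and $k(A)<\infty$.

Suppose that $K$ is finitely generated. Choose a transcendence basis $t_1,\ldots,t_p$ of $\ol K$ with $t_1\in k_A$, and let $F$ be the algebraic closure of $\Q(t_2,\ldots,t_p)$. Then $KF$ is the function field of a curve over $F$. Since $A$ is geometrically simple and cannot be defined over $F$, its constant part is zero. So it suffices to prove the theorem over $KF$.

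Now let $K=F(\Gamma)$. After a finite extension, condition (a) of Section \ref{sec_logs} holds. A counterexample to the theorem involves only countably many representations, so we may assume that $F$ is countable. Choose $t_1\in K\setminus F$ and a transcendence basis of $F$. This basis has a finite subset $t_2,\ldots,t_p$ such that $k_A$ is algebraic over $\Q(t_1,\ldots,t_p)$. Embed the algebraic closure of the field generated by the remaining basis elements in $\C$, and enlarge $F$ to the algebraic closure of $\C(t_2,\ldots,t_p)$. This changes neither the ranks nor $\gamma(A)$, and condition (b) now holds as well.

It remains to bound $r(A,V)$ for the non-trivial irreducible constituents $V$ of the given representations. They have dimension at most $d$. In case (i) we may assume $d\ge2$, and Proposition \ref{slopes}(i) allows us to apply Theorem \ref{criterion} with $\kappa=1/(d(d-1))$. In case (ii), we replace each $V$ by the conjugate given by Proposition \ref{slopes}(ii), which does not change $r(A,V)$. We then apply Theorem \ref{criterion} with $\kappa=1/(8d^3)$.
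\end{proof}

\begin{corollary}\label{back_to_intro}
Theorem \ref{intro_result} holds.
\end{corollary}
\begin{proof}
Part (i) is Theorem \ref{main}(i). If $L/L_0$ is abelian, then $\Ind_L^K1$ is a sum of $[L:L_0]$ representations of the form $\Ind_{L_0}^K\chi$. So part (ii) follows from Theorem \ref{main}(ii). By Jordan's theorem, there is an integer $J(n)$ such that every finite subgroup of $\operatorname{GL}_n(\C)$ has an abelian subgroup of index at most $J(n)$. Hence every irreducible Artin representation of dimension at most $n$ is a constituent of some $\Ind_{L_0}^K\chi$ with $[L_0:K]\le J(n)$. This proves (iii), with $\gamma_n=8J(n)^3$.
\end{proof}

We end with three consequences. The first concerns the Kummer varieties of \cite{HP}.

\begin{corollary}
Let $A$ be an abelian variety over a finitely generated field $K$ of characteristic zero, with $\gamma(A)>2d(2d-1)$. If $r$ is large enough, then every point of degree at most $d$ on $\Km(A^r)=A^r/\{\pm1\}$ lies in the image of a proper algebraic subgroup of $A^r$.
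\end{corollary}
\begin{proof}
Such a point lifts to a point of $A(L)^r$ with $[L:K]\le 2d$. By Theorem \ref{intro_result}(i), the coordinates of the lift are linearly dependent once $r$ is large.
\end{proof}

\begin{corollary}
Let $A$ be a complex abelian variety with $\gamma(A)>d(d-1)$. If $r$ is large enough, then $A^r$ is not a quotient of the Jacobian of any curve of gonality at most $d$.
\end{corollary}
\begin{proof}
Apply Theorem \ref{intro_result}(i) with $K=\C(t)$. If $L=\C(Y)$, then $A(L)/A(\C)=\Hom(\operatorname{Jac}Y,A)$.
\end{proof}

\begin{corollary}
Let $Y$ be a smooth projective curve of genus $g\ge2$ over a finitely generated field $K$ of characteristic zero, with $\gamma(\operatorname{Jac}Y)>d(d-1)$. Then $\#Y(L)$ is bounded as $L$ ranges over the extensions of $K$ of degree at most $d$. This applies to the curve of Example \ref{hyperelliptic} when $2g-1>3d(d-1)$.
\end{corollary}
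\begin{proof}
The uniform Mordell--Lang theorem \cite{DGH,kuhne} gives a constant $c(g)$ with the following property: a complex curve of genus $g$, embedded in its Jacobian by means of one of its points, meets any subgroup of rank $r$ in at most $c(g)^{r+1}$ points. So $\#Y(L)\le c(g)^{1+\rk(\operatorname{Jac}Y)(L)}$, and we conclude by Theorem \ref{intro_result}(i).
\end{proof}

\end{document}
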